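\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\TMF}{\mathit{TMF}}
\newcommand{\co}{\colon\thinspace}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\LBr}{LBr}
\DeclareMathOperator{\BW}{BW}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Mod}{Mod}
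\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\fib}{fib}

\begin{document}

\title{Brauer groups of regular ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

The Brauer group of a regular domain can be read off from its field of fractions. Auslander and Goldman showed that it embeds in the Brauer group of that field, and asked whether the image consists of the classes unramified at all primes of height one \cite{AG-brauer}. Work of Gabber and \v{C}esnavi\v{c}ius shows that it does \cite{gabber,cesnavicius}.

An $\EE_\infty$-ring spectrum $R$ also has a Brauer group $\Br(R)$ of Morita equivalence classes of Azumaya algebras \cite{BRS,toen}. For connective $R$ it was calculated by Antieau and Gepner \cite{antieau-gepner}. For periodic ring spectra such as $K$-theory, earlier calculations concern subgroups. Gepner and Lawson \cite{GL} studied the \emph{algebraic} Azumaya algebras, whose homotopy groups form a graded Azumaya algebra over $\pi_*R$. They showed that these are Morita trivial over $KU$, and that the kernel of $\Br(KO)\to\Br(KU)$ has order two. Mor carried out a similar relative calculation for the $K(1)$-local sphere \cite{mor}. Antieau, Meier and Stojanoska studied the subgroup of \'etale-locally trivial classes. They asked whether every class in $\Br(\TMF)$ is locally trivial on the moduli stack of elliptic curves, and raised the corresponding question for other regular even-periodic stacks \cite[Question~1.5]{AMS}. There was reason for caution: Hopkins and Lurie found many non-algebraic classes in the $K(n)$-local Brauer group of a Lubin--Tate spectrum \cite{HL}.

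In this paper we calculate the whole Brauer group of every $\EE_\infty$-ring $R$ whose homotopy groups form a regular noetherian ring concentrated in even degrees. We may assume that $\pi_*R$ is a domain, with graded fraction field $F$. Theorem~\ref{thm:main} then gives an isomorphism
\[
\Br(R)\cong\bigcap_{\mathrm{ht}\,\p=1}\Br\big((\pi_*R)_\p\big)\subset\Br(F),
\]
where the groups on the right are Brauer groups of graded rings. If $R$ is even-periodic, it follows that every Azumaya $R$-algebra is Morita equivalent to an algebraic one, and that $\Br(R)$ is the Brauer--Wall group $\BW(\pi_0R)$. There is no restriction on the dimension or on the residue characteristics.

The first part of the proof concerns complete local rings. We show that the reduction of an Azumaya algebra $A$ to a residue field is central simple, although the residue field need not be homotopy commutative. We then lift its simple module one parameter at a time. The obstruction groups do not vanish, as one expects from \cite{HL}. However, a nonzero obstruction would allow us to build a localized quotient of $A$ out of finitely many torsion modules, contradicting the faithfulness of $A$. The second part of the proof passes from complete local rings to general ones by gluing along arithmetic squares.

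Section~\ref{sec:calculations} contains the applications. We find that
\[
\Br(KU)=0,\qquad \Br(KO)\cong\ZZ/2,\qquad \Br(E)\cong\BW(k)
\]
for a Lubin--Tate spectrum $E$ with residue field $k$. We answer the question of Antieau--Meier--Stojanoska affirmatively, in its general form. Together with their calculations, this gives $\Br(\TMF)[1/2]\cong\ZZ/3$. The finite ambiguity in their $2$-primary calculation is not resolved here.

Finally, we show that regularity cannot be dropped, or even weakened to reducedness. Theorem~\ref{thm:singular} gives an even-periodic $\EE_\infty$-ring whose $\pi_0$ is an irreducible plane curve singularity, together with an Azumaya algebra that is not Morita equivalent to an algebraic one on any \'etale cover.

\section{Homological algebra}

In this section we establish the graded forms of the classical injectivity and purity theorems that we will need.

\subsection{Graded Azumaya algebras}

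Our commutative graded rings are concentrated in even degrees. Their modules and algebras are $\ZZ$-graded and obey the Koszul sign rule. Elements and ideals are homogeneous, and the words \emph{field}, \emph{local} and \emph{complete} have their graded meanings; in particular, completions are formed degreewise. A graded ring is \emph{regular} if it is noetherian and the maximal ideal of each of its local rings is generated by a regular sequence. This is equivalent to regularity of the underlying ring. A regular ring is a finite product of domains. A map of finitely generated reflexive modules over such a domain is an isomorphism if it is so at the primes of height at most one.

An algebra $C$ over a graded ring $S$ is \emph{Azumaya} if it is finitely generated, projective and faithful, and $C\otimes_SC^\op\to\End_S(C)$ is an isomorphism. We write $\Br(S)$ for the group of Morita equivalence classes \cite[\S2.2]{GL}. Such an algebra is projective as a bimodule over itself \cite[\S2.4]{GL}. Hence its higher Hochschild cohomology vanishes, and a $C$-module that is projective over $S$ is projective over $C$. By the density theorem, a finite-dimensional algebra over a graded field is Azumaya if and only if it is simple and its graded center is the ground field.

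\begin{lemma}\label{lem:AG}
Let $S$ be a regular graded domain with fraction field $F$, and let $C$ be an Azumaya $S$-algebra. Suppose $N$ is a finitely generated $C$-module, reflexive over $S$, such that $C\otimes F\to\End_F(N\otimes F)$ is an isomorphism. Then $N$ is projective over $S$ and $C\cong\End_S(N)$. In particular, $\Br(S)\to\Br(F)$ is injective.
\end{lemma}

\begin{proof}
At a prime $\p$ of height one, $C_\p\to\End(N_\p)$ is a map of algebras that are free modules of the same rank. It is injective modulo $\p$ because $C_\p/\p$ is simple, so it is an isomorphism. By reflexivity $C\cong\End_S(N)$. Over a regular domain, a reflexive module whose endomorphism ring is projective is itself projective \cite[Theorem~4.4]{AG-orders}. For the last statement, if $C\otimes F\cong\End_F(V)$, take $N$ to be the double dual of a finitely generated $C$-submodule spanning $V$.
\end{proof}

\begin{lemma}\label{lem:alglift}
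If $S$ is a complete noetherian local graded ring with residue field $k=S/\m$, every Azumaya $k$-algebra lifts to an Azumaya $S$-algebra.
\end{lemma}

\begin{proof}
Call the algebra $C$. The obstruction to extending a lift over $S/\m^n$, free as a module, to one over $S/\m^{n+1}$ lies in $HH^3(C,C\otimes\m^n/\m^{n+1})=0$. The limit of these lifts is Azumaya by Nakayama's lemma.
\end{proof}

\subsection{Unramified classes}

\begin{definition}
For a regular graded domain $S$ with fraction field $F$, let $\Br_\nr(S)\subset\Br(F)$ be the group of classes that lie in $\Br(S_\p)$ for every prime $\p$ of height one.
\end{definition}

By going-down, this group is functorial for flat maps of regular domains.

If $S=O[u^{\pm1}]$, where $|u|=2$ and $O$ is an ungraded domain, then $\Br(S)$ is the Brauer--Wall group $\BW(O)$. We recall Small's description of it \cite{small}; see also \cite[\S7.1]{GL}. There is a natural homomorphism $\BW(O)\to\ZZ/2$, the \emph{type}. It is surjective exactly when $2$ is a unit, in which case the rank two algebra $O[u^{\pm1/2}]$ has nonzero type. Its kernel $\BW^0(O)$ lies in a natural exact sequence
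\begin{equation}\label{eq:small}
0\to\Br(O)\to\BW^0(O)\to H^1_\et(O,\ZZ/2)\to0,
\end{equation}
whose first term is the ordinary Brauer group.

\begin{proposition}\label{prop:purity-periodic}
If $S$ is a regular graded domain with a unit of degree two, then $\Br(S)=\Br_\nr(S)$.
\end{proposition}

\begin{proof}
Write $O=S_0$ and let $\alpha\in\BW(F_0)$ be unramified. If its type is nonzero, then $2$ is nonzero in $O$ and lies in no prime of height one, so it is a unit. After subtracting a class in $\BW(O)$ we may therefore assume that $\alpha$ has type zero. Its image in $H^1_\et(F_0,\ZZ/2)$ is unramified, and so comes from $H^1_\et(O,\ZZ/2)$ by purity of the branch locus. Subtracting again, we may assume that $\alpha\in\Br(F_0)$.

The maps $H^1_\et(O_\p,\ZZ/2)\to H^1_\et(F_0,\ZZ/2)$ are injective, so $\alpha$ lies in the ordinary Brauer group of $O_\p$ for each $\p$ of height one. The intersection of these groups is $H^2_\et(O,\mathbb{G}_m)$ \cite[Theorem~1.2]{cesnavicius}. This group is torsion, and so equals $\Br(O)$ \cite[II, Theorem~1]{gabber}.
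\end{proof}

The next result is needed only for ring spectra that are not even-periodic.

\begin{proposition}\label{prop:purity-complete}
If $S$ is a complete regular local graded ring, then $\Br(S)=\Br_\nr(S)$.
\end{proposition}

\begin{proof}
Let $\Delta$ be an Azumaya $F$-algebra with unramified class. For each $\p$ of height one, $\Delta$ contains an Azumaya $S_\p$-order: write it as the endomorphism algebra of a module over the generic fiber of an Azumaya $S_\p$-algebra, and choose a lattice in that module. Any $S$-order in $\Delta$ is Azumaya at all but finitely many such $\p$. Changing it at those primes and intersecting its localizations, we obtain a reflexive order $\Lambda$ that is Azumaya in height one.

Put $S'=S[u^{\pm1}]$ with $|u|=2$, and $\Lambda'=\Lambda\otimes_SS'$. By Proposition~\ref{prop:purity-periodic} there is an Azumaya $S'$-algebra $C$ that is generically Morita equivalent to $\Lambda'$. Choose a $C$-$\Lambda'$-bimodule $N$, finitely generated and reflexive over $S'$, that induces the generic equivalence. As in Lemma~\ref{lem:AG}, $N$ induces a Morita equivalence at each prime of height one, and $C=\End_{\Lambda'}(N)$. For a right $\Lambda$-module $M$, define a right $C$-module
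\[
\Phi(M)=\Hom_{\Lambda'}(N,M\otimes_SS').
\]

Let $N_1,N_2$ and $C_1,C_2$ be the two pullbacks of $N$ and $C$ to the regular domain $S''=S'\otimes_SS'$. Then $\Phi(N)=\Hom_{\Lambda\otimes S''}(N_2,N_1)$ is reflexive over $S''$, and $C_1\otimes C_2^\op$ acts on it, generically as the full endomorphism algebra. By Lemma~\ref{lem:AG}, $\Phi(N)$ is projective over $S''$. The action map $N\otimes_SS'\to N$ induces a map of projective $S'$-modules
\[
\Phi(N)\otimes_{S''}S'\to\End_{\Lambda'}(N)=C.
\]
This is an isomorphism in height one, where $N$ is projective over $\Lambda'$, and hence is an isomorphism. Thus the action map has a $\Lambda'$-linear section. The section lands in $M\otimes_SS'$ for some finitely generated $\Lambda$-submodule $M\subset N$. It follows that $N$ is the image of an idempotent
\[
e=\sum e_nu^n\in E[u^{\pm1}],\qquad E=\End_\Lambda(M).
\]

We claim that $N$ has a nonzero finitely generated $\Lambda$-summand. Let $J$ be the graded radical of $E$, which is nilpotent modulo $\m E$. If all $e_n$ were in $J$, then $e$ would lie in $\m E[u^{\pm1}]$ and we would have $N=\m N$. This is impossible for a nonzero finitely generated torsion-free $S'$-module. So some $e_n$ is not in $J$. Since $E/J$ is semisimple and $S$ is complete, there are an element $a\in E$ and a nonzero idempotent $\epsilon\in E$ with $e_na\equiv\epsilon$ modulo $J$. Then $\epsilon e_na\epsilon$ is an automorphism of $\epsilon M$. It factors through a shift of $N$ because $e_n$ does, which proves the claim.

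Let $M_0$ be such a summand. Then $\Phi(M_0)$ is a finitely generated summand of $\Phi(N)$, so it is projective over $S'$ and hence over $C$. The natural map
\[
\Hom_\Lambda(M_0,N)=\Hom_{\Lambda'}(M_0\otimes_SS',N)\to\Hom_C(\Phi(M_0),C)
\]
of reflexive $S'$-modules is an isomorphism, since it is one in height one by Morita theory. Its target is projective over $S$, and therefore so is the summand $\End_\Lambda(M_0)$ of its source. This algebra is Azumaya in height one, because $M_0$ is torsion-free. Being projective, it is Azumaya, and it represents the class of $\Delta$.
\end{proof}

\section{Obstruction theory}

In this section we calculate the Brauer group in the complete local case. We write $R_*=\pi_*R$. We call an $\EE_\infty$-ring $R$ \emph{regular} if $R_*$ is even and regular, and we call it a domain, local, or complete if $R_*$ is so. Tensor products of spectra are over $R$, and modules are left modules.

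\subsection{Modules of rank one}

Recall that an $R$-algebra $A$ is Azumaya if it is a compact generator of $\Mod_R$ and $A\otimes A^\op\to\End_R(A)$ is an equivalence. A compact module is a generator exactly when it is \emph{faithful}, meaning that tensoring with it kills no nonzero module. The functor $P\mapsto P\otimes A$ is then an equivalence from $R$-modules to $A$-bimodules.

Every Azumaya $R_*$-algebra is the homotopy of an Azumaya $R$-algebra, unique up to equivalence (\cite{BRS}, \cite[\S3.3]{GL}). This defines a natural homomorphism $\Br(R_*)\to\Br(R)$. It is an isomorphism when $R_*$ is a field, since then all modules are free. For a regular domain $R$ with graded fraction field $F$, localization therefore defines the \emph{generic class}
\[
\gamma\co\Br(R)\to\Br(F).
\]
By Lemma~\ref{lem:AG}, the composite $\Br(R_*)\to\Br(R)\to\Br(F)$ is injective.

\begin{lemma}\label{lem:compact}
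Let $A$ be an Azumaya $R$-algebra and $T$ any $R$-algebra. A $T\otimes A$-module $Y$ that is compact over $T$ is compact over $T\otimes A$.
\end{lemma}

\begin{proof}
The bimodule $A$ is compact, since it corresponds to $R$. So $Y=A\otimes_AY$ lies in the thick subcategory generated by the induced module $A\otimes Y$.
\end{proof}

\begin{definition}
An $A$-module $X$ has \emph{rank one} if it is compact and $R\to\End_A(X)$ is an equivalence.
\end{definition}

\begin{lemma}\label{lem:rankone}
An Azumaya $R$-algebra $A$ is Morita trivial if and only if it has a module of rank one. Any two such modules differ by tensoring with an invertible $R$-module.
\end{lemma}

\begin{proof}
Both statements follow from Morita theory once we know that a module $X$ of rank one is a generator. Put $X^\vee=\Hom_A(X,A)$. The compact bimodule $X\otimes X^\vee$ has the form $P\otimes A$ for a compact $R$-module $P$, and
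\[
\End_R(P)\simeq\End_A(X)\otimes\End_{A^\op}(X^\vee)\simeq R.
\]
Thus $P$ is invertible. As $X^\vee\otimes P^{-1}$ is compact over $R$, the module $A\simeq X\otimes X^\vee\otimes P^{-1}$ lies in the thick subcategory generated by $X$.
\end{proof}

\subsection{Quotient algebras}

Suppose $R$ is even and $x\in R_e$ is not a zero divisor. The cofiber $T=R/x$ admits an associative $R$-algebra structure \cite[Corollary~3.2]{angeltveit}, and we fix one. The Bockstein $\beta$ is the composite $T\to\Sigma^{e+1}R\to\Sigma^{e+1}T$; it satisfies $\beta^2=0$. The following facts go back to Strickland and Angeltveit \cite{strickland,angeltveit}.

\begin{lemma}\label{lem:quotient}
\begin{enumerate}
\item The map $\beta$ is a derivation up to homotopy.
\item $\End_R(T)$ is free on $1$ and $\beta$ as a module over the algebra $T^\op$ of right multiplications.
\item The fiber $I$ of the multiplication $\mu\co T\otimes T\to T$ is equivalent to $\Sigma^{e+1}T$ as a $T$-bimodule.
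\end{enumerate}
\end{lemma}

\begin{proof}
The module $T\otimes T$ has cells in dimensions $0$, $e+1$, $e+1$ and $2e+2$. A map $T\otimes T\to T$ of odd degree is therefore determined by its restrictions along the two unit maps $T\to T\otimes T$. Both $\beta\mu$ and $\mu(\beta\otimes1+1\otimes\beta)$ restrict to $\beta$, which proves (1). Statement (2) follows by applying $\Hom_R(-,T)$ to $R\to T\to\Sigma^{e+1}R$.

For (3), the ring $L=\pi_*(T\otimes T^\op)$ is free over $R_*/x$ on $1$ and a class $a$ of degree $e+1$. This class acts by zero on $\pi_*T$ for reasons of parity, so $a^2=0$. We have $\pi_*I=aL\cong\Sigma^{e+1}\pi_*T$ as $L$-modules. The universal coefficient spectral sequence for bimodule maps $I\to\Sigma^{e+1}T$ has $E_2$-term
\[
\Ext_L(R_*/x,R_*/x)=(R_*/x)[q],
\]
with $q$ of total degree $-e-2$. It is concentrated in even total degrees and so degenerates. Hence the isomorphism on homotopy groups is realized by a bimodule map.
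\end{proof}

Now let $R$ be regular and local, with maximal ideal $\m$ generated by a regular sequence $x_1,\dots,x_d$ and residue field $k=R_*/\m$. We write
\[
K_j=R/x_1\otimes\dots\otimes R/x_j,\qquad S_j=\pi_*K_j=R_*/(x_1,\dots,x_j),\qquad K=K_d.
\]
Each $S_j$ is a regular local domain, and every $K$-module is free.

\begin{proposition}\label{prop:residue}
If $R$ is regular and local and $A$ is an Azumaya $R$-algebra, then $B=\pi_*(K\otimes A)$ is an Azumaya $k$-algebra.
\end{proposition}

\begin{proof}
The algebra $B$ is nonzero and finite-dimensional. The Bocksteins induce odd $k$-linear derivations $\beta_1,\dots,\beta_d$ of $B$, which anticommute and square to zero.

We first show that $\End_k(B)$ is generated by left multiplications, right multiplications and the $\beta_i$. Since $K\otimes A$ is a free right $K$-module,
\[
\End_k(B)\cong\pi_*(K\otimes\End_R(A))\cong\pi_*(K\otimes A\otimes A^\op).
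\]
By the K\"unneth isomorphism over $K$, this ring is generated by $\pi_*(K\otimes A)$ and $\pi_*(K\otimes A^\op)$. The former acts by left multiplications. The latter acts through $\pi_*(\End_R(K)\otimes A^\op)$. By Lemma~\ref{lem:quotient}(2), this last ring is spanned by the monomials in the $\beta_i$ over $\pi_*(K^\op\otimes A^\op)$, which acts by right multiplications. Two consequences follow.
\begin{enumerate}
\item[(a)] A two-sided ideal of $B$ stable under all $\beta_i$ is $0$ or $B$.
\item[(b)] An element of the graded center $Z$ of $B$ that is killed by all $\beta_i$ lies in $k$, since multiplication by it is central in $\End_k(B)$.
\end{enumerate}

Next, $1$ is not in the image of any $\beta_i$. Put $T=\bigotimes_{j\ne i}R/x_j$ and $N=\pi_*(T\otimes A)$. The ring map $N\to B$ has kernel $x_iN$, and the image of $\beta_i$ is the image of the annihilator of $x_i$ in $N$. If it contained $1$, we could write $1=t+x_iy$ with $x_it=0$. Then $x_iN=x_i^2N$, and so $x_iN=0$ by Nakayama's lemma. This gives $T[1/x_i]\otimes A=0$, contradicting the faithfulness of $A$.

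The center $Z$ is stable under derivations. If $Z\neq k$, the exterior algebra on the $\beta_i$ has nonzero socle on $Z/k$, so there is a $z\in Z\setminus k$ with all $\beta_iz\in k$. By the previous paragraph all $\beta_iz$ vanish, contradicting (b). Thus $Z=k$.

For simplicity we use an argument from the theory of differentiably simple rings \cite{block}. Let $I$ be a minimal nonzero two-sided ideal. For any two-sided ideal $J$, the sum $J+\beta_iJ$ is a two-sided ideal, and $\beta_i$ induces a surjective bimodule map $J\to(J+\beta_iJ)/J$ of odd degree. The largest ideal whose bimodule composition factors are all shifts of $I$ is therefore stable under the $\beta_i$. By (a) it is $B$. Hence $B$ has a bimodule quotient that is a shift of $I$, giving a nonzero homogeneous bimodule map $B\to I\subset B$. The image of $1$ is a nonzero element of $Z=k$, so $I=B$.
\end{proof}

\subsection{Lifting modules}

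Extending the previous terminology, we say that a $K_j\otimes A$-module $X$ has rank one if it is compact and the unit map induces an isomorphism $S_j\cong\pi_*\End_{K_j\otimes A}(X)$.

\begin{proposition}\label{prop:lift}
Let $R$ be complete, regular and local, let $A$ be an Azumaya $R$-algebra, and let $1\le j\le d$. If $K_j\otimes A$ has a module of rank one, then so does $K_{j-1}\otimes A$.
\end{proposition}

\begin{proof}
Write $x=x_j$, $e=|x|$, $\p=(x_1,\dots,x_j)$, $B=K_{j-1}\otimes A$ and $\bar B=R/x\otimes B$. For a $B$-module $Y$, let $\bar Y=R/x\otimes Y$ be the induced $\bar B$-module. Let $X$ be a $\bar B$-module of rank one. Maps $Y\to X$ of $B$-modules are adjoint to maps $\bar Y\to X$ of $\bar B$-modules.

\medskip\noindent\emph{Step 1: the module $X$ at $\p$.}
Proposition~\ref{prop:residue}, applied to $R_\p$, shows that $\pi_*\bar B_\p$ is a finite-dimensional simple algebra. Its modules are sums of shifts of one simple module, and $\pi_*$ identifies the homotopy category of $\bar B_\p$-modules with the category of these. Since $X$ is compact, the graded endomorphism ring of $X_\p$ is the fraction field of $S_j$, which is even. Thus $X_\p$ is simple and is not equivalent to any of its odd shifts. In particular, $S_j$ acts faithfully on $\pi_*X$.

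By Lemma~\ref{lem:quotient}(3), the counit lies in a cofiber sequence of $\bar B$-modules
\[
\Sigma^{e+1}X\to\bar X\to X\to\Sigma^{e+2}X.
\]
The counit is surjective on homotopy groups, so the last map is an element of $S_j$ that annihilates $\pi_*X$. It is therefore zero. We fix a splitting $\bar X\simeq X\oplus\Sigma^{e+1}X$ whose first projection is the counit.

\medskip\noindent\emph{Step 2: a tower.}
Put $r_n=ne+1$, an odd integer. We will construct $B$-modules
\[
\dots\to Y_3\to Y_2\to Y_1=X
\]
and maps $b_n\co Y_n\to\Sigma^{r_n}X$ with $Y_{n+1}=\fib(b_n)$. Writing $a_n\co Y_n\to X$ for the map down the tower, we require that the adjoints of $a_n$ and $b_n$ give an equivalence
\begin{equation}\label{eq:cells}
\bar Y_n\simeq X\oplus\Sigma^{r_n}X.
\end{equation}
Step 1 provides $b_1$. Given $b_n$, consider the induced map
\[
\bar b_n\co X\oplus\Sigma^{r_n}X\simeq\bar Y_n\to\Sigma^{r_n}\bar X\simeq\Sigma^{r_n}X\oplus\Sigma^{r_n+e+1}X.
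\]
Its first component is the adjoint of $b_n$, which is the projection to $\Sigma^{r_n}X$. Its second component vanishes on $\Sigma^{r_n}X$, because $X$ has no endomorphisms of odd degree. So $\bar b_n$ is the direct sum of the identity of $\Sigma^{r_n}X$ and a map
\[
f\co X\to\Sigma^{r_n+e+1}X,\qquad f\in S_j,
\]
and $\bar Y_{n+1}\simeq\fib(f)$. If $f=0$, this fiber is $X\oplus\Sigma^{r_{n+1}}X$, and we let $b_{n+1}$ be adjoint to the second projection. In terms of \eqref{eq:cells}, the map $\bar Y_{n+1}\to\bar Y_n$ is then the identity on the first summand and zero on the second.

\medskip\noindent\emph{Step 3: the obstruction $f$ vanishes.}
Suppose that $f\neq0$, and localize everything at $\p$ for this step. Then $f$ is invertible and $\bar Y_{n+1}=0$. Each $Y_i$ is built from finitely many shifts of $X$, so $x$ acts nilpotently on it. Hence $Y_{n+1}=0$.

Consider the $B$-modules $M$ with finitely generated homotopy groups and $M[1/x]\ne0$. The module $B$ is one, because $A$ is faithful and $K_{j-1}[1/x]\neq0$. Choose such an $M$ for which the length of $\pi_*\bar M$ over $\pi_*\bar B$ is minimal. This length is positive by Nakayama's lemma, so after shifting $M$ there is a nonzero map $M\to X=Y_1$. It does not lift to $Y_{n+1}=0$. Let $i\le n$ be the largest index for which it has a lift $\phi\co M\to Y_i$.

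Both $a_i\phi$ and $b_i\phi$ are then nonzero. Equivalently, both components of
\[
\bar\phi\co\bar M\to\bar Y_i\simeq X\oplus\Sigma^{r_i}X
\]
are nonzero. The two summands are nonisomorphic simple modules, so $\bar\phi$ is surjective on homotopy groups. Replacing $M$ by $\fib(\phi)$ lowers the length by two and leaves $M[1/x]$ unchanged. This contradicts minimality. Therefore $f=0$, and the tower continues indefinitely.

\medskip\noindent\emph{Step 4: the limit.}
Let $Y=\lim Y_n$. Since $R/x$ is a finite $R$-module, $\bar Y\simeq\lim\bar Y_n\simeq X$. The module $Y$ is $x$-complete, the ring $R_*$ is $x$-adically complete, and $(\pi_*Y)/x\subset\pi_*X$ is finitely generated. By Nakayama's lemma for derived complete modules, $\pi_*Y$ is finitely generated. As $S_{j-1}$ has finite global dimension, $Y$ is compact over $K_{j-1}$, and hence over $B$ by Lemma~\ref{lem:compact}.

It follows that $E=\End_B(Y)$ has finitely generated homotopy groups, and
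\[
E/x\simeq\Hom_B(Y,\bar Y)\simeq\End_{\bar B}(X).
\]
The composite $R_*\to\pi_*E\to\pi_*(E/x)=S_j$ is the quotient map. So $x$ acts injectively on $\pi_*E$ with quotient $S_j$, and $R_*\to\pi_*E$ is surjective by Nakayama's lemma. A noetherian local ring is a domain if its quotient by a nonzero divisor in the maximal ideal is one; thus $\pi_*E$ is a domain. For $i<j$ we have $Y[1/x_i]=0$, so by compactness $x_i$ is nilpotent in $\pi_*E$, and hence zero. We obtain a surjection $S_{j-1}\to\pi_*E$ that is an isomorphism modulo $x$. Its kernel $I$ satisfies $I=xI$, and so vanishes. Therefore $Y$ has rank one.
\end{proof}

\begin{theorem}\label{thm:complete}
If $R$ is complete, regular and local with graded residue field $k$, the maps
\[
\Br(k)\leftarrow\Br(R_*)\to\Br(R)
\]
are isomorphisms.
\end{theorem}

\begin{proof}
Suppose first that $A$ is an Azumaya $R$-algebra with $\pi_*(K\otimes A)\cong\End_k(W)$. An idempotent of rank one splits off a rank one $K\otimes A$-module. By $d$ applications of Proposition~\ref{prop:lift}, followed by Lemma~\ref{lem:rankone}, $A$ is Morita trivial.

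For a general $A$, Proposition~\ref{prop:residue} and Lemma~\ref{lem:alglift} give an algebraic Azumaya $R$-algebra $C$ with $(\pi_*C)/\m\cong\pi_*(K\otimes A)$. Since $C$ is free as a module,
\[
\pi_*(K\otimes A\otimes C^\op)\cong\pi_*(K\otimes A)\otimes_k\pi_*(K\otimes A)^\op
\]
as algebras. This is an endomorphism algebra, so $[A]=[C]$. Thus the right-hand map is surjective, and we already know that it is injective. The left-hand map is surjective by Lemma~\ref{lem:alglift}, and by the first paragraph its kernel maps to zero in $\Br(R)$.
\end{proof}

\section{Descent}

In this section we pass from complete local rings to all regular rings.

\subsection{Arithmetic squares}

We begin with a consequence of the known algebraicity of Picard groups \cite{baker-richter,mathew-stojanoska}, and recall the argument.

\begin{lemma}\label{lem:pic}
If $R$ is a regular domain and $x\in R_*$ is nonzero, every invertible $R[1/x]$-module extends to an invertible $R$-module.
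\end{lemma}

\begin{proof}
Let $P$ be an invertible module over a regular local $\EE_\infty$-ring. Then $K\otimes P$ is a shift of $K$, which we may assume even. If $M$ has finitely generated homotopy and $M/x_i$ is even, then $M$ is even by Nakayama's lemma, and $x_i$ acts injectively on $\pi_*M$. By descending induction, $x_1,\dots,x_d$ is a regular sequence on $\pi_*P$ with one-dimensional quotient. So $\pi_*P$ is free of rank one.

An invertible $R[1/x]$-module therefore has invertible homotopy groups. These extend to a reflexive $R_*$-module of rank one, which is invertible by Lemma~\ref{lem:AG}. Projective modules, and maps between them, can be realized by $R$-modules.
\end{proof}

\begin{proposition}\label{prop:glue}
Let $R\to R'$ be a map of regular domains, and let $x\in R_*$ have nonzero image in $R'_*$. If $R/x\to R'/x$ is an equivalence, there is an exact sequence
\[
0\to\Br(R)\to\Br(R')\oplus\Br(R[1/x])\to\Br(R'[1/x]),
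\]
whose last map is the difference of the restrictions.
\end{proposition}

\begin{proof}
The symmetric monoidal functor
\[
\Mod_R\to\Mod_{R'}\times_{\Mod_{R'[1/x]}}\Mod_{R[1/x]}
\]
is an equivalence. Indeed, its right adjoint forms the pullback, and the unit and counit are equivalences both modulo $x$ and after inverting $x$. We may therefore glue dualizable modules, algebras, and modules over algebras.

Suppose an Azumaya algebra $A$ has modules $X'$ and $X''$ of rank one over $R'$ and $R[1/x]$. Over $R'[1/x]$ they differ by an invertible module. By Lemma~\ref{lem:pic} we may alter $X'$ so that they agree, and glue them to an $A$-module $X$. This is dualizable over $R$, hence compact over $A$. The map $R\to\End_A(X)$ is an equivalence after both base changes, so $X$ has rank one. This proves injectivity.

For exactness in the middle we glue generators, following \cite{toen,antieau-gepner}. Let $A'$ and $A''$ be Azumaya algebras over $R'$ and $R[1/x]$ whose classes agree over $R'[1/x]$. Then $R'\otimes A''\simeq\End(G)$ for a compact generator $G$ of right $A'[1/x]$-modules. Replace $A''$ by $\End_{A''}(A''\oplus\Sigma A'')$, and so $G$ by $G\oplus\Sigma G$. By the localization theorem \cite{neeman}, $G$ is now the localization of a compact right $A'$-module $G'$. The sum $G'\oplus A'/x$ is a compact generator with the same localization. Replacing $A'$ by its endomorphism algebra, we have $A'[1/x]\simeq R'\otimes A''$ as algebras. The glued algebra $A$ is dualizable and faithful, and $A\otimes A^\op\to\End_R(A)$ is an equivalence, since all three properties hold after both base changes.
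\end{proof}

\begin{lemma}\label{lem:colim}
The functor $\Br$ preserves filtered colimits of $\EE_\infty$-rings.
\end{lemma}

\begin{proof}
Let $\mathcal{C}$ be the symmetric monoidal $\infty$-category of small idempotent-complete stable $\infty$-categories. It is compactly generated \cite[Corollary~4.25]{BGT}, by the object corepresenting the space of arrows. The unit and the tensor square of this generator corepresent objects and commutative squares, so they are compact too. The group $\Br(R)$ is the Picard group of $\Mod_{\Perf(R)}(\mathcal{C})$ \cite[Theorem~3.15]{antieau-gepner}. The compact objects of this category form a symmetric monoidal subcategory containing the invertible objects.

If $R=\operatorname{colim}R_i$ is a filtered colimit, then $\Perf(R)=\operatorname{colim}\Perf(R_i)$. The category of compact modules over a filtered colimit of algebras in $\mathcal{C}$ is the colimit of their categories of compact modules, and Picard groups preserve filtered colimits of symmetric monoidal categories.
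\end{proof}

\subsection{Purity for ring spectra}

Fix a regular domain $R$. Call a commutative $R$-algebra \emph{admissible} if it is obtained from $R$ by finitely many operations of two kinds: inverting a set of nonzero elements, and completing a local ring at one member of a regular system of parameters. Admissible algebras are regular domains, and their homotopy groups are flat over $R_*$. Completing one parameter at a time, as in \cite[\S3]{cesnavicius}, gives the following induction principle.

\begin{lemma}\label{lem:induction}
Let $\mathcal{P}$ be a class of admissible algebras with the following properties.
\begin{enumerate}
\item It contains the complete local ones and is closed under localization.
\item If $T$ is admissible and $T_\p\in\mathcal{P}$, then $T[1/f]\in\mathcal{P}$ for some $f\notin\p$.
\item Suppose $T\to T'$ is a flat map of admissible algebras and $T/x\simeq T'/x$ for some nonzero $x\in T_*$. If $T'$ and $T[1/x]$ are in $\mathcal{P}$, then so is $T$.
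\end{enumerate}
Then $\mathcal{P}$ contains every admissible algebra.
\end{lemma}

\begin{proof}
We first show that $T\in\mathcal{P}$ if all $T_\p$ are. Let $I\subset T_0$ consist of $0$ and the nonzero $f$ with $T[1/f]\in\mathcal{P}$. It is closed under multiplication by $T_0$. If $f,g\in I$ and $h=f+g$ are all nonzero, applying (3) to $T[1/h]\to T[1/hg]$ and $x=f$ gives $h\in I$. So $I$ is an ideal. By (2), the homogeneous $f$ with $T[1/f]\in\mathcal{P}$ generate the unit ideal of $T_*$. Thus $1$ is a sum of multiples of them of degree zero, and $1\in I$.

It remains to treat local $T$, by induction on the dimension $d$. If $d=0$, then $T$ is complete. Otherwise choose regular parameters $x_1,\dots,x_d$, put $T^{0}=T$, and let $T^{j}$ be the completion of $T^{j-1}$ at $x_j$. Each $T^j$ is local with the same parameters, and $T^d$ is complete. The local rings of $T^{j-1}[1/x_j]$ have dimension less than $d$, so this algebra lies in $\mathcal{P}$. By (3) and descending induction, every $T^j$ lies in $\mathcal{P}$.
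\end{proof}

\begin{theorem}\label{thm:main}
Let $R$ be an $\EE_\infty$-ring such that $R_*$ is a regular noetherian domain concentrated in even degrees. Then the generic class is an isomorphism
\[
\gamma\co\Br(R)\xrightarrow{\ \sim\ }\Br_\nr(R_*).
\]
\end{theorem}

\begin{proof}
To see that the image is unramified, we may suppose that $R_*$ is a graded discrete valuation ring. The functor $M\mapsto\pi_*M/\text{torsion}$, from compact $R$-modules to free $R_*$-modules, is then symmetric monoidal. Indeed, compact modules are finite sums of shifts of $R$ and of torsion modules, and the assertion is clear for these. The functor therefore preserves duals. It takes a faithful module to a nonzero one, so it takes an Azumaya $R$-algebra to an Azumaya $R_*$-algebra with the same generic class.

For injectivity, suppose $\gamma(\alpha)=0$ and let $\mathcal{P}$ be the class of admissible algebras over which $\alpha$ vanishes. It contains the complete local ones by Theorem~\ref{thm:complete} and Lemma~\ref{lem:AG}. Conditions (2) and (3) of Lemma~\ref{lem:induction} follow from Lemma~\ref{lem:colim} and Proposition~\ref{prop:glue}. Hence $\alpha=0$.

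For surjectivity, let $\alpha\in\Br_\nr(R_*)$. Let $\mathcal{P}$ be the class of admissible $T$ for which the image of $\alpha$ in $\Br_\nr(T_*)$ comes from $\Br(T)$. Condition (1) follows from Proposition~\ref{prop:purity-complete}, and (2) from Lemma~\ref{lem:colim}. In the situation of (3), the classes over $T'$ and $T[1/x]$ agree over $T'[1/x]$, by the injectivity just proved. They therefore glue by Proposition~\ref{prop:glue}. Hence $R\in\mathcal{P}$.
\end{proof}

Recall that $R$ is even-periodic if $R_*$ is even and has a unit of degree two. Combining the theorem with Proposition~\ref{prop:purity-periodic} on each connected component gives the following analogue of Mathew's calculation of Galois groups \cite[Theorem~6.29]{mathew}.

\begin{corollary}\label{cor:periodic}
Let $R$ be an even-periodic $\EE_\infty$-ring with $\pi_0R$ regular noetherian. Then every Azumaya $R$-algebra is Morita equivalent to an algebraic one, and $\BW(\pi_0R)\to\Br(R)$ is an isomorphism.
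\end{corollary}

\section{Calculations}\label{sec:calculations}

\subsection{$K$-theory and Lubin--Tate spectra}

\begin{theorem}
We have $\Br(KU)=0$ and $\Br(KO)\cong\ZZ/2$.
\end{theorem}

\begin{proof}
By Corollary~\ref{cor:periodic}, $\Br(KU)\cong\BW(\ZZ)$. This vanishes by \eqref{eq:small}, since $2$ is not a unit and $\Br(\ZZ)=H^1_\et(\ZZ,\ZZ/2)=0$. Hence $\Br(KO)$ is the kernel of $\Br(KO)\to\Br(KU)$, which Gepner and Lawson showed to be $\ZZ/2$ \cite[\S\S7.2--7.3]{GL}.
\end{proof}

Thus every Azumaya $KO$-algebra is Morita equivalent either to $KO$ or to the quaternion algebra constructed in \cite{GL}.

\begin{example}
Let $E$ be a Lubin--Tate spectrum of any height over a perfect field $k$ of characteristic $p$. Theorem~\ref{thm:complete} gives $\Br(E)\cong\BW(k)$. For finite $k$ this has order $4$ if $p$ is odd and order $2$ if $p=2$. For algebraically closed $k$ the orders are $2$ and $1$. In particular, none of the non-algebraic $K(n)$-local classes of \cite{HL} comes from $\Br(E)$.
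\end{example}

\begin{example}
For an ordinary field $k$, the cochain algebra $C^*(BU(n);k)$ has homotopy ring $k[c_1,\dots,c_n]$, which is complete and local in the graded sense. A finite-dimensional graded division algebra over $k$ is concentrated in degree zero. So the Brauer group of this coconnective ring spectrum is the ordinary Brauer group of $k$.
\end{example}

\subsection{Topological modular forms}

Let $(\mathcal{X},\mathcal{O})$ be a nonconnective spectral Deligne--Mumford stack. Following \cite{AMS}, we write $\LBr(\mathcal{X},\mathcal{O})\subset\Br(\mathcal{X},\mathcal{O})$ for the subgroup of classes that vanish on an \'etale cover.

\begin{theorem}\label{thm:stack}
Suppose that $\mathcal{O}$ is locally even-periodic and that the underlying stack $\mathcal{X}$ is connected, regular and noetherian. Then there is an exact sequence
\[
0\to\LBr(\mathcal{X},\mathcal{O})\to\Br(\mathcal{X},\mathcal{O})\to\ZZ/2.
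\]
The last map is zero unless $2$ is invertible on $\mathcal{X}$. A class with nonzero image is \'etale-locally represented by the algebra with homotopy ring $(\pi_0\mathcal{O})[u^{\pm1/2}]$.
\end{theorem}

\begin{proof}
On a connected even-periodic affine \'etale chart with underlying ring $O$, Corollary~\ref{cor:periodic} identifies the restriction of a class with an element of $\BW(O)$. Its type is compatible with further restriction, and so is constant on $\mathcal{X}$. This defines the last map. By \eqref{eq:small}, a class of type zero becomes an ordinary Brauer class on an \'etale double cover, and so is \'etale-locally trivial. If the type is nonzero, then $2$ is a unit on every chart, and the class differs from that of $O[u^{\pm1/2}]$ by one of type zero.
\end{proof}

Let $(\mathcal{M},\mathcal{O})$ be the derived moduli stack of elliptic curves. Antieau, Meier and Stojanoska identify $\Br(\TMF)$ with $\Br(\mathcal{M},\mathcal{O})$. They show that $\LBr(\mathcal{M},\mathcal{O})[1/2]\cong\ZZ/3$, and that $\LBr(\mathcal{M},\mathcal{O})_{(2)}$ surjects onto $(\ZZ/2)^\infty$ with kernel of order at most $8$ \cite[Theorem~1.3]{AMS}. The stack $\mathcal{M}$ is connected and smooth over $\ZZ$, and $2$ is not invertible on it. Theorem~\ref{thm:stack} therefore turns these into statements about the full Brauer group.

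\begin{corollary}
We have $\Br(\TMF)=\LBr(\mathcal{M},\mathcal{O})$. In particular, $\Br(\TMF)$ is a torsion group, its odd part is $\ZZ/3$, and its $2$-primary part surjects onto $(\ZZ/2)^\infty$ with kernel of order at most $8$.
\end{corollary}

\subsection{A singular example}

We finish by showing that Corollary~\ref{cor:periodic} can fail when $\pi_0R$ is a one-dimensional domain. Let $k$ be an algebraically closed field of characteristic $3$, and put
\[
Q=k[[s,t]],\qquad D=s^2t^2-t^3-s^4.
\]
If $s$ and $t$ are given weights $3$ and $4$, the initial form of $D$ is the irreducible polynomial $-(t^3+s^4)$. Hence $Q/D$ is a domain.

\begin{theorem}\label{thm:singular}
There are an even-periodic $\EE_\infty$-ring $R$ with $\pi_0R=Q/D$ and an Azumaya $R$-algebra $A$ that is not Morita equivalent to an algebraic Azumaya algebra, even after a faithful \'etale extension.
\end{theorem}

\begin{proof}
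\emph{The ring $R$.}
For $a$ in the maximal ideal of $Q$, let
\[
H_a=Q[z]/(z^3-Dz-a),\qquad \St(H_a)=D^b(H_a)/\Perf(H_a).
\]
The ring $H_a$ is a complete local hypersurface. The stable $\infty$-category $\St(H_a)$ is idempotent-complete, its objects are represented by $H_a$-modules that are finite and free over $Q$, and its graded groups of maps are Tate Ext groups \cite{buchweitz}.

The polynomial $z^3-Dz$ is additive. So the tensor product over $Q$ of an $H_a$-module and an $H_b$-module is an $H_{a+b}$-module, with $z$ acting as $z\otimes1+1\otimes z$. The change of variables $H_a\otimes_QH_b\cong H_{a+b}\otimes_QH_b$ shows that this product is free if one factor is free and the other is $Q$-free. Thus $H_0$ is a cocommutative Hopf algebra, $\St(H_0)$ is symmetric monoidal with unit $Q=H_0/z$, and each $\St(H_a)$ is a module over $\St(H_0)$.

Let $R$ be the $\EE_\infty$-ring of endomorphisms of the unit. The module $Q$ has a $2$-periodic complete resolution with differentials $z$ and $z^2-D$, and so
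\[
R_*=(Q/D)[u^{\pm1}],\qquad |u|=2.
\]
For a local hypersurface, support gives a bijection between thick subcategories of the stable category and specialization-closed subsets of the singular locus \cite{takahashi}. The singular locus of $H_0$ is the irreducible set $V(z,D)$. An object therefore generates $\St(H_0)$ as soon as it is nonzero after localizing at the prime $(D)$ of $Q$. This holds for the unit, so $\St(H_0)\simeq\Perf(R)$ as symmetric monoidal categories.

\medskip\noindent\emph{The algebra $A$.}
The cubic $q(w)=w^3+sw^2+tw+s$ has discriminant $D$, and $M=Q[w]/q\cong k[[t,w]]$ is a domain. Put $z=sw^2+(s^2+t)w\in M$. If $w_1,w_2,w_3$ are the roots of $q$ and $z_1,z_2,z_3$ the corresponding conjugates of $z$, then
\begin{align*}
z_1-z_2&=(w_1-w_2)(t-sw_3)=(w_1-w_2)\,q'(w_3)\\
&=(w_1-w_2)(w_1-w_3)(w_2-w_3).
\end{align*}
This expression is invariant under cyclic permutations and has square $D$. The conjugates of $z$ are thus $z_1$ and $z_1\pm\sqrt D$, and its minimal polynomial is $Z^3-DZ-h$. Here $h$ is the norm of $z$, which lies in $(s,t)$. It follows that $H_h\cong Q[z]\subset M$ is a domain, and that $M$ is an $H_h$-module.

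The algebra $\End_Q(M)$, with $z$ acting by the commutator, is an algebra in $H_0$-modules. Its image $A$ in $\St(H_0)\simeq\Perf(R)$ is the endomorphism $R$-algebra of $M\in\St(H_h)$, by the adjunction between $-\otimes_QM$ and $\Hom_Q(M,-)$. The map $A\otimes A^\op\to\End_R(A)$ is an equivalence, because the corresponding map for the matrix algebra $\End_Q(M)$ is an isomorphism of $H_0$-modules.

If $A$ vanished at $(D)$, then $M_{(D)}$ would be projective over $(H_h)_{(D)}$. Being an algebra of rank one, it would equal $(H_h)_{(D)}$. This is impossible, since their discriminants over $Q_{(D)}$ are $D$ and $D^3$. So $A$ is a generator, and hence an Azumaya $R$-algebra.

\medskip\noindent\emph{The class of $A$ is not algebraic.}
The ring $Q/D$ is strictly henselian, so faithful \'etale extensions of $R$ have sections and it suffices to work over $R$. Moreover, $\BW(Q/D)\cong\ZZ/2$, with representatives of ranks one and two. If the class of $A$ were algebraic, there would therefore be an object $X\in\St(H_h)$ such that $\pi_*\End(X)$ is free over $R_*$ of rank $r\in\{1,2\}$. Represent $X$ by a $Q$-free module.

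Mapping a complete resolution of $X$ into $X$ gives a $2$-periodic complex $C$ of finite free $Q$-modules with $H^0C\oplus H^1C\cong(Q/D)^r$. The ring $Q$ is regular, and $\Tor^Q_i(Q/D,k)$ is $k$ for $i=0,1$ and zero otherwise. By universal coefficients,
\[
\dim_k\big(H^0(C\otimes_Qk)\oplus H^1(C\otimes_Qk)\big)=2r.
\]
On the other hand, the complete resolution is split over $Q$. So $C\otimes_Qk$ calculates the Tate self-extensions of $X\otimes_Qk$ over $k[z]/z^3$. The nonfree indecomposable modules over this ring are $k$ and $k[z]/z^2$, and each Tate Ext group between two of them is one-dimensional. If $X\otimes_Qk$ has $n$ such summands, we find $2n^2=2r$.

Hence $n=1$, and the rank of $X$ over $Q$ is not divisible by $3$. But $X$ is a module over the domain $H_h$, whose fraction field has degree $3$ over that of $Q$. This is a contradiction.
\end{proof}

\end{document}
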